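\documentclass[11pt,a4paper]{article}
\usepackage[margin=.8in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Seg}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ATSP}{\operatorname{ATSP}}
\newcommand{\STSP}{\operatorname{STSP}}
\newcommand{\COR}{\operatorname{COR}}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\md}{\mathrm{mid}}

\title{The traveling salesman polytope needs $n\log n$ binary variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

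\begin{abstract}
A binary formulation of a polytope $P$ is a linear system in continuous and 0/1 variables whose solutions project to a set with convex hull $P$.

The traveling salesman polytope on $n$ cities has a formulation of polynomial size with $O(n\log n)$ binary variables. The known lower bounds are at most linear in $n$. They are derived from extension complexity, which for this polytope is only $2^{O(n)}$.

We determine the right order: every formulation with at most $2^{n^{1/30}}$ inequalities has $\Omega(n\log n)$ binary variables, and a similar statement holds for semidefinite formulations. Hence sequential convexification takes $\Omega(n\log n)$ steps, whichever compact model and binarizations are chosen. The proof shows that every convex subset of the polytope that contains $n^{(1-\eps)n}$ tours has a face projecting onto a large correlation polytope. As a by-product, the Raz--Spieker bound on the nondeterministic communication complexity of the Hamiltonicity of two matchings improves from $\Omega(n\log\log n)$ to the optimal $\Omega(n\log n)$.
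\end{abstract}

\section{Introduction}

A combinatorial optimization problem can be written as a mixed-integer program in many ways, and the models differ widely in how many variables they require to be integer. When these variables are bounded, they can be replaced with 0/1 variables by means of \emph{binarizations} \cite{DGH,ACD}. The number $k$ of binary variables then controls the basic solution methods: enumeration leads to $2^k$ linear programs, and the sequential convexification procedure of Balas \cite{Balas} reaches the convex hull in $k$ steps.

The traveling salesman problem (TSP) is the standard test case for comparing models. For $n$ cities, the following three are representative.
\begin{itemize}
\item The compact model of Miller, Tucker and Zemlin \cite{MTZ} has one binary variable per arc, hence $\Theta(n^2)$ in total.
\item Cevallos, Weltge and Zenklusen \cite{CWZ} gave a model of polynomial size with $O(n\log n)$ integer variables. This order is obtained by encoding the sequence of the cities with a logarithmic binarization.
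\item The dynamic program of Held and Karp \cite{HK} yields a model with no integer variables, but with $2^{\Theta(n)}$ inequalities.
\end{itemize}

Dash, G\"unl\"uk and Hildebrand \cite{DGH} compared binarizations through their split closures and raised the question of how strong those with few variables can be. Aprile, Conforti and Di Summa \cite{ACD} compared them by counting the variables that have to be convexified. They proved that the logarithmic binarization is best among the hypercube binarizations, and pointed to a trade-off between the number of variables and their notion of rank. In these works the underlying model is given, and its variables are binarized one at a time. Here we let both the model and the encoding vary: how few binary variables does a compact formulation of the TSP need?

Counting tours does not settle this. A formulation only has to produce the right convex hull, so a single value of the binary variables may leave a linear program that covers very many tours. Lower bounds for such formulations were first proved by Hildebrand, Weismantel and Zenklusen \cite{HWZ}, for matchings. Cevallos et al.\ \cite{CWZ} showed that the TSP needs $\Omega(n/\log n)$ general integer variables, and Schade, Sinha and Weltge \cite{SSW} treated stable sets and knapsacks. For binary variables, the bound $\Omega(n)$ follows from the theorem of Rothvoss \cite{Rot} that linear formulations of the TSP have size $2^{\Omega(n)}$, because $k$ binary variables can be eliminated at the cost of a factor about $2^k$ in size. We know of no better published bound. This argument cannot go beyond $O(n)$, in view of the third model above.
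\medskip

We close the gap between $n$ and $n\log n$. The paper proceeds as follows.
\begin{itemize}
\item In Section~\ref{sec:form} we give the definitions and a compact formulation with $\lceil n/2\rceil\lceil\log n\rceil$ binary variables.
\item In Section~\ref{sec:switch} we describe a system of two-state switches that produces a correlation polytope inside the traveling salesman polytope. Each switch needs a path $U$ and a city $u$ that can be visited either just before or just after $U$.
\item In Section~\ref{sec:words} we show that such pairs $(U,u)$ are plentiful in every random word of high entropy. This is the main technical step.
\item In Section~\ref{sec:main} we prove that every convex subset of the traveling salesman polytope that contains $n^{(1-\eps)n}$ tours has a face projecting onto a correlation polytope of order $n^{\Omega(1)}$ (Theorem~\ref{thm:structure}). It follows that every linear formulation of size at most $2^{n^{1/30}}$, and every semidefinite formulation of size at most $2^{n^{1/200}}$, has $\Omega(n\log n)$ binary variables (Corollary~\ref{cor:binary}). This holds for the symmetric and for the asymmetric problem.
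\item In Section~\ref{sec:main} we also obtain the tight bound $\Omega(n\log n)$ for the communication problem of Raz and Spieker \cite{RS}, who proved $\Omega(n\log\log n)$ (Corollary~\ref{cor:RS}).
\end{itemize}

Several ingredients are borrowed. Finding a correlation polytope in a face by means of gadgets is the method of Fiorini et al.\ \cite{FMPTW}; see also \cite{AT}. The new difficulty is that the gadgets must be found inside an arbitrary, and very sparse, set of tours. To do so we choose a good scale by an entropy decrement, as in \cite{Tao}; we condition until further conditioning has little effect, in the spirit of \cite{RT}; and we use one step of dependent random choice \cite{FS}. The results are asymptotic, and we make no attempt to optimize constants.

\section{Formulations of the traveling salesman polytope}\label{sec:form}

We write $[n]:=\{1,\dots,n\}$. Logarithms and entropies are in base 2, and $\eps:=10^{-9}$ throughout.

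\subsection{Binary variables and disjunctions}

A \emph{tour} is a directed Hamiltonian cycle on $[n]$. We identify a tour with its incidence vector, and also with the word that lists the cities in order, starting from city 1. The convex hull of the tours is $\ATSP(n)$, and $\STSP(n)$ is its undirected counterpart.

The \emph{size} of a polyhedron is the number of inequalities in its description. The size of a spectrahedron is the order of its matrix inequality. Equations are not counted.

\begin{definition}
A \emph{binary formulation} of a polytope $P$ with $k$ binary variables consists of a polyhedron $Q\subseteq\R^h\times[0,1]^k$ and an affine map $\pi$ such that
\[
P=\conv\,\pi\big(\{(x,y)\in Q: y\in\{0,1\}^k\}\big).
\]
Its size is the size of $Q$. If $Q$ is a spectrahedron, the formulation is \emph{semidefinite}.
\end{definition}

Given such a $Q$, \emph{convexifying} $y_i$ means replacing $Q$ with the convex hull of its faces $y_i=0$ and $y_i=1$. By \cite{Balas}, convexifying the variables $y_i$, $i\in I$, one after the other gives $\conv\{(x,y)\in Q:y_i\in\{0,1\}\ \forall i\in I\}$. Fixing the integer variables in all possible ways gives the following.

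\begin{observation}\label{obs:union}
In each of the cases below, $P=\conv(C_1\cup\dots\cup C_K)$, where each $C_i$ is an affine image of the intersection of $Q$ with an affine subspace.
\begin{enumerate}[i)]
\item $Q$ is a binary formulation of $P$ with $k$ binary variables, and $K=2^k$.
\item Convexifying $k$ variables of $Q$ gives a set that projects onto $P$, and $K=2^k$.
\item $Q$ is a formulation of $P$ with general integer variables that take $k_1,k_2,\dots$ values, and $K=\prod_ik_i$.
\end{enumerate}
\end{observation}

\subsection{An upper bound}

The next lemma is a variant of the bound in \cite{CWZ}. It uses about half of the $\log((n-1)!)$ bits that are needed to name a tour.

\begin{lemma}\label{le:upper}
For $n\ge3$, $\ATSP(n)$ and $\STSP(n)$ have binary formulations of size $O(n^3)$ with $\lceil n/2\rceil\lceil\log n\rceil$ binary variables.
\end{lemma}

\begin{proof}
Let $w=(w_{vj})$ be a doubly stochastic $n\times n$ matrix, where $w_{vj}=1$ means that city $v$ is in position $j$. Positions are taken cyclically. Introduce variables $f_{uvj}\ge0$ for $u\ne v$, and impose
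\[
\textstyle\sum_vf_{uvj}=w_{uj},\qquad\sum_uf_{uvj}=w_{v,j+1},\qquad x_{uv}=\sum_jf_{uvj}.
\]
For odd $j\in[n]$ add the equation $y_j=\sum_vw_{vj}(v-1)_2$, where $(v-1)_2\in\{0,1\}^{\lceil\log n\rceil}$ is the binary expansion of $v-1$. Every tour extends to a solution with $y$ binary.

Conversely, let $y$ be binary. The vectors $(v-1)_2$ are distinct vertices of the cube, so the odd columns of $w$ are unit vectors. By Birkhoff's theorem, $w$ is a convex combination of permutation matrices with these same odd columns. One of any two consecutive positions is odd, so $f_{uvj}=w_{uj}w_{v,j+1}$, which is an affine function of the even columns. Hence $x$ is a convex combination of tours. Finally, $\STSP(n)$ is a projection of $\ATSP(n)$.
\end{proof}

\subsection{The correlation polytope}

Let $\COR(m):=\conv\{(b_ib_j)_{1\le i\le j\le m}:b\in\{0,1\}^m\}$. We use the following known results.

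\begin{theorem}\label{thm:cor}
A polyhedron that has $\COR(m)$ as an affine image has size at least $(3/2)^m$ \cite{FMPTW,KW}. A spectrahedron with this property has size $2^{\Omega(m^{2/13})}$ \cite{LRS}.
\end{theorem}

\begin{lemma}[Sauer \cite{Sauer}, Shelah \cite{Shelah}]\label{le:sauer}
If $\mathcal B\subseteq\{0,1\}^m$ and $|\mathcal B|\ge2^{m-1}$, then there is $I\subseteq[m]$ with $|I|=\lfloor m/2\rfloor$ such that $\mathcal B$ projects onto $\{0,1\}^I$.
\end{lemma}

\section{Switches}\label{sec:switch}

\subsection{Switch systems}

\begin{definition}
A \emph{switch system} consists of $N$ \emph{switches} and of \emph{tokens} of three types, $p$, $q$ and $s$. Each switch owns one token of each type, and each token is owned by one or two switches. A switch in state $0$ \emph{claims} its $s$-token. A switch in state $1$ claims its $p$-token and its $q$-token. A vector of states $e\in\{0,1\}^N$ is \emph{admissible} if no token is claimed twice.
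\end{definition}

\begin{lemma}\label{le:system}
For every $m\ge2$ there is a switch system with $N\le16m^2$ and the following property. The convex hull $A$ of the admissible vectors has a face $G$ with vertices $e(b)$, $b\in\{0,1\}^m$, and for all $i\le j$ one fixed coordinate of $e(b)$ equals $b_ib_j$ for every $b$.
\end{lemma}

\begin{proof}
Take Boolean variables $b_i$ for $i\in[m]$, and $c_{ij}^{\alpha\beta}$ for $i<j$ and $\alpha,\beta\in\{0,1\}$. Consider the $4m(m-1)$ constraints
\[
\text{not }(c_{ij}^{\alpha\beta}=1\text{ and }b_i\ne\alpha),\qquad
\text{not }(c_{ij}^{\alpha\beta}=1\text{ and }b_j\ne\beta).
\]
To a variable that occurs in $k$ constraints we associate a chain of $2k$ switches. In this chain, switches $2l-1$ and $2l$ share their $s$-token, and switches $2l$ and $2l+1$ share their $q$-token. Odd switches represent the variable, and even switches represent its negation. Each constraint forbids two literals from being both true. We pick two switches that represent these literals and were not picked for another constraint, and we let them share their $p$-token. All other tokens have one owner. In total $N=16m(m-1)$.

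The inequality $e_g+e_h\ge1$ is valid for $A$ if $g,h$ share an $s$-token, and $e_g+e_h\le1$ is valid if they share a $q$-token. On the face where all these inequalities are tight, states alternate along every chain. So the vertices of this face correspond exactly to the assignments that satisfy the constraints. The inequalities $\sum_{\alpha,\beta}c_{ij}^{\alpha\beta}\le1$ are valid on this face. Let $G$ be the face where they are tight as well. Its vertices correspond to the vectors $b\in\{0,1\}^m$, and they satisfy $c_{ij}^{11}=b_ib_j$ and $b_i=b_ib_i$.
\end{proof}

\subsection{Switches in a tour}

A \emph{placement} of a switch system assigns a city to each token, and a tuple $\omega_g=(U,u,y,w)$ to each switch $g$. Here $U$ is a nonempty word over $[n]$, and $u,y,w$ are cities. If $p,q,s$ are the cities assigned to the tokens of $g$, the \emph{paths} of $g$ are the words
\[
y\,u\,U\,s\quad\text{in state }0,\qquad\qquad w\,p\,U\,u\ \text{ and }\ y\,q\quad\text{in state }1.
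\]
A tour \emph{realizes} $e\in\{0,1\}^N$ if it contains the paths of all switches, in the states given by $e$, as pairwise vertex-disjoint subpaths.

\begin{lemma}\label{le:face}
Assume that some tour realizes some vector. Then there are a face $F_0$ of $\ATSP(n)$ and a coordinate projection $\rho_0$ such that $\rho_0(F_0)\subseteq A$, and every tour that realizes a vector $e$ lies in $F_0$ and is mapped to $e$.
\end{lemma}

\begin{proof}
Write $\omega_g=(U_g,u_g,y_g,w_g)$, and let $p_g,q_g,s_g$ be the cities of the tokens of $g$. Let $\alpha_g$ and $\zeta_g$ be the first and the last city of $U_g$. By the assumption, the $U_g$ are disjoint paths with at most $n-3$ cities, the $y_g$ are distinct, and neither $u_g$ nor $y_g$ lies on $U_g$.

Let $F_0$ be the convex hull of the tours in which, for every $g$,
\begin{itemize}
\item $U_g$ is a subpath, and the predecessor of $\alpha_g$ is $u_g$ or $p_g$;
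\item the successor of $\zeta_g$ is $u_g$ or $s_g$, and the successor of $y_g$ is $u_g$ or $q_g$.
\end{itemize}
These conditions set some arc variables to zero, so $F_0$ is a face. Let the $g$-th coordinate of $\rho_0$ be the variable of the arc $\zeta_gu_g$. A tour that realizes $e$ lies in $F_0$ and is mapped to $e$, by inspection of the paths.

Now take any tour in $F_0$, with image $e$. If $e_g=0$, the tour contains the arc $\zeta_gs_g$. If $e_g=1$, it cannot contain $u_g\alpha_g$, which would close a subtour, and it cannot contain $y_gu_g$, since $u_g$ is entered from $\zeta_g$. Hence it contains $p_g\alpha_g$ and $y_gq_g$. A token claimed twice would therefore give a city with two successors or two predecessors. So $e$ is admissible.
\end{proof}

\subsection{An example}

We will have to place switches using only the tours of a given large set. The following example shows that the paths $U$ cannot be kept short. Let $K\approx n^{\eps}$ divide $n$, split the cities into $K$ equal classes, and consider the tours that visit the classes in the cyclic order $1,2,\dots,K,1,2,\dots$ There are $n^{(1-\eps-o(1))n}$ such tours. If $uU$ occurs in one of them and $Uu$ in another, then $K$ divides $|U|+1$.

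In general, the cities that may precede or follow $U$ can depend on all of $U$ in an arbitrary way. The next section deals with this.

\section{Words of high entropy}\label{sec:words}

From now on $n$ is sufficiently large, $L$ is the power of 4 with $n^{1/4}/4<L\le n^{1/4}$, and
\[
\Delta:=2\eps\log n,\qquad\eta:=1/100,\qquad\gamma:=n^{-1/400}.
\]
In this section $X=X_1\dots X_L$ is a random word over $[n]$ with
\begin{equation}\label{eq:entropy}
H(X)\ge L(\log n-\Delta).
\end{equation}
We write $X_B$ for the subword on an interval $B$, and $X_{(a,b)}:=X_{a+1}\dots X_{b-1}$. The symbol $J_B$ denotes a uniformly random position in $B$, independent of everything else. Thus $X_{J_B}$ is a random letter of $X_B$ whose position is not revealed.

Let $d(\cdot,\cdot)$ be the total variation distance. If $\mu$ is the average of at most four distributions $\mu_i$, then $H(\mu)-\operatorname{avg}_iH(\mu_i)$ is the average relative entropy of the $\mu_i$ with respect to $\mu$. So Pinsker's inequality gives
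\begin{equation}\label{eq:pinsker}
d(\mu_i,\mu_j)\le3\sqrt{H(\mu)-\operatorname{avg}_lH(\mu_l)}.
\end{equation}

\begin{observation}\label{obs:tails}
Let $Y$ take values in a set of size $K$. For a random variable $Z$, let $p(Y|Z)$ be the conditional probability, given $Z$, of the value that $Y$ takes.
\begin{enumerate}[i)]
\item For $D>1$, $\ \Pr[p(Y|Z)>D/K]\le(\log K-H(Y|Z)+1)/\log D$.
\item For any $Z_1,\dots,Z_k$, $\ \Pr[\,p(Y|Z_1,\dots,Z_i)<\eta/K\text{ for some }0\le i\le k\,]\le\eta$.
\end{enumerate}
\end{observation}

\begin{proof}
The variable $\log(Kp(Y|Z))$ has mean $\log K-H(Y|Z)$. Its negative part has mean at most 1, because $t\log(1/t)\le1$ for $0<t\le1$. Markov's inequality for its positive part gives i).

For ii), fix a value $v$. Partition the event that $\Pr[Y=v\mid Z_1,\dots,Z_i]<\eta/K$ for some $i$ according to the first such $i$ and to the values of $Z_1,\dots,Z_i$. On each part, $Y=v$ has conditional probability less than $\eta/K$. Now sum over $v$.
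\end{proof}

\subsection{Choosing a scale}

Let $\varphi_j$ be the conditional law of $X_j$ given $X_{<j}$, and let $\psi_j$ be its conditional law given $X_{>j}$. These are random distributions on $[n]$. Their averages over $j$ in an interval $B$ are denoted by $\Phi_B$ and $\Psi_B$. We also set
\[
\delta_j^+:=\log n-H(X_j|X_{<j}),\qquad\delta_j^-:=\log n-H(X_j|X_{>j}).
\]
By \eqref{eq:entropy} and the chain rule, each of these two nonnegative sequences has average at most $\Delta$.

\begin{lemma}\label{le:scale}
There are consecutive intervals $B_0,B_1,B_2,B_3\subseteq[L]$ of a common length $M\ge n^{1/8}/2$ such that, with $X_\md:=X_{B_1\cup B_2}$:
\begin{enumerate}[i)]
\item $\E\,d(\Phi_{B_2},\Phi_{B_3})\le\eta$ and $\E\,d(\Psi_{B_0},\Psi_{B_1})\le\eta$;
\item the laws of $(X_\md,X_{J_{B_0}})$ and $(X_\md,X_{J_{B_3}})$ are at distance at most $\eta$;
\item the sum of $\delta_j^++\delta_j^-$ over the four intervals is at most $40M\Delta$.
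\end{enumerate}
\end{lemma}

\begin{proof}
Consider the tree of intervals with root $[L]$, in which each interval $B$ is split into four equal children $B_0,\dots,B_3$, from left to right. Let $h:=\lfloor\frac12\log_4L\rfloor\ge\frac1{17}\log n$. Choose a depth uniformly in $\{0,\dots,h-1\}$, and then a uniform node $B$ at that depth. Its children have length $M\ge\sqrt L\ge n^{1/8}/2$. We show that they satisfy i)--iii) with positive probability.

The quantity $\theta^+(B):=\E H(\Phi_B)-\operatorname{avg}_i\E H(\Phi_{B_i})$ is nonnegative by concavity. Its averages over the $h$ levels form a telescoping sum. Every node $B'$ satisfies
\[
\log n-\operatorname{avg}_{j\in B'}\delta_j^+\le\E H(\Phi_{B'})\le\log n,
\]
so this sum is at most $\Delta$. Hence $\theta^+(B)$ has mean at most $\Delta/h$. The same holds for the quantity $\theta^-(B)$ defined with $\Psi$.

For ii) we attach side information $Z_B$ to the nodes. At the root it is constant. Given $Z_B$, we put
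\[
Z_{B_1}=Z_{B_2}:=Z_B,\qquad Z_{B_0}=Z_{B_3}:=(Z_B,X_\md).
\]
Define
\[
\Gamma(B):=H(X_{J_B}|Z_B)-H(X_B|Z_B)/|B|.
\]
Then $\Gamma(B)\ge0$, because $H(X_{J_B}|Z_B)\ge\operatorname{avg}_{j\in B}H(X_j|Z_B)$. Also $\Gamma([L])\le\Delta$. The chain rule and subadditivity give
\begin{equation}\label{eq:sub}
H(X_B|Z_B)\le\textstyle\sum_iH(X_{B_i}|Z_{B_i}).
\end{equation}
Let $\xi$ be an independent uniform element of $\{0,3\}$, and let $Y:=X_{J_{B_\xi}}$. Since conditioning does not increase entropy,
\begin{align*}
H(X_{J_B}|Z_B)&\ge\tfrac14H(X_{J_{B_1}}|Z_B)+\tfrac14H(X_{J_{B_2}}|Z_B)+\tfrac12H(Y|Z_B,X_\md)\\
&=\operatorname{avg}_iH(X_{J_{B_i}}|Z_{B_i})+\tfrac12I(\xi;Y\mid Z_B,X_\md).
\end{align*}
As $\xi$ is independent of $(Z_B,X_\md)$, the last mutual information equals $I(\xi;Y,Z_B,X_\md)$. It is therefore at least $\theta^0(B):=I(\xi;Y,X_\md)$. Together with \eqref{eq:sub}, this gives
\[
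\Gamma(B)\ge\operatorname{avg}_i\Gamma(B_i)+\tfrac12\theta^0(B).
\]
By telescoping, $\theta^0(B)$ has mean at most $2\Delta/h\le68\eps$.

By \eqref{eq:pinsker} and Jensen's inequality, the three quantities in i) and ii) are at most $3\sqrt{\theta^+(B)}$, $3\sqrt{\theta^-(B)}$ and $3\sqrt{\theta^0(B)}$. So each has mean at most $3\sqrt{68\eps}\le\eta/5$, and exceeds $\eta$ with probability at most $1/5$. The average of $\delta^+_j+\delta^-_j$ over $B$ has mean at most $2\Delta$, so iii) fails with probability at most $1/5$. The four failure probabilities add up to less than 1.
\end{proof}

\subsection{Letters that fit at both ends}

For positions $2\le a<b\le L$ and a value $U$ of $X_{(a,b)}$ of positive probability, define the sets of likely continuations to the right and to the left:
\begin{align*}
S_{ab}(U)&:=\{v:\Pr[X_b=v\mid X_{(a,b)}=U]\ge\eta/n\},\\
P_{ab}(U)&:=\{(y,v):\Pr[X_{a-1}X_a=yv\mid X_{(a,b)}=U]\ge\eta/n^2\}.
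\end{align*}
Let $B_0,\dots,B_3$ and $M$ be as in Lemma~\ref{le:scale}, and let $D:=2^{(80\Delta+1)/\eta}=2^{100}n^{16000\eps}$.

\begin{lemma}\label{le:overlap}
Choose $a\in B_1$, $b\in B_2$ and $y,u\in[n]$ uniformly, independently of each other and of $X$, and put $U=X_{(a,b)}$. Then
\[
\Pr[\,u\in S_{ab}(U)\text{ and }(y,u)\in P_{ab}(U)\,]\ge\eta^2/(2D^3).
\]
\end{lemma}

\begin{proof}
For $b\in B_2$ and $a\in B_1$ let
\[
S_b:=\bigcap_{a'\in B_1}S_{a'b}(X_{(a',b)}),\qquad P_a:=\bigcap_{b'\in B_2}P_{ab'}(X_{(a,b')}).
\]
The set $S_b$ depends only on the letters of $X_\md$ before position $b$, and $P_a$ only on those after position $a$. By Observation~\ref{obs:tails}~ii),
\begin{equation}\label{eq:true}
\Pr[X_b\notin S_b]\le\eta,\qquad\Pr[(X_{a-1},X_a)\notin P_a]\le\eta.
\end{equation}
Let $\tau:=\eta/D$, and define two sets of letters, both determined by $X_\md$:
\[
R^+:=\{v:\textstyle\Pr_b[v\in S_b]\ge\tau\},\qquad R^-:=\{v:\textstyle\Pr_{a,y}[(y,v)\in P_a]\ge\tau\}.
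\]
We show that $R^+\cap R^-$ is large on average.

For every $b\in B_2$,
\[
\varphi_b([n]\setminus R^+)\le\varphi_b([n]\setminus S_b)+\varphi_b(\{v:\varphi_b(v)>D/n\})+\frac Dn\,|S_b\setminus R^+|.
\]
Take expectations and average over $b$. The first term contributes at most $\eta$, by \eqref{eq:true} and because $S_b$ is determined by $X_{<b}$. The second contributes at most $\eta$, by Observation~\ref{obs:tails}~i) and Lemma~\ref{le:scale}~iii). The third contributes at most $D\tau=\eta$, by the definition of $R^+$. Thus $\E\,\Phi_{B_2}([n]\setminus R^+)\le3\eta$. For $j\in B_3$, the set $R^+$ is determined by $X_{<j}$. So Lemma~\ref{le:scale}~i) gives
\begin{equation}\label{eq:plus}
\Pr[X_{J_{B_3}}\notin R^+]=\E\,\Phi_{B_3}([n]\setminus R^+)\le4\eta.
\end{equation}

For the other direction, let $\psi'_a$ be the conditional law of $(X_{a-1},X_a)$ given $X_{>a}$. Its second marginal is $\psi_a$, so
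\[
\psi_a([n]\setminus R^-)\le\psi'_a([n]^2\setminus P_a)+\psi'_a(\{\psi'_a>D/n^2\})+\frac D{n^2}\,|\{(y,v)\in P_a:v\notin R^-\}|.
\]
We have $2\log n-H(X_{a-1},X_a|X_{>a})=\delta^-_{a-1}+\delta^-_a$, and the average of this over $a\in B_1$ is at most $80\Delta$. Hence each term again contributes at most $\eta$, and $\E\,\Psi_{B_1}([n]\setminus R^-)\le3\eta$. For $j\in B_0$, the set $R^-$ is determined by $X_{>j}$. Therefore
\[
\Pr[X_{J_{B_0}}\notin R^-]=\E\,\Psi_{B_0}([n]\setminus R^-)\le4\eta.
\]

Since $R^-$ is a function of $X_\md$, Lemma~\ref{le:scale}~ii) turns this into $\Pr[X_{J_{B_3}}\notin R^-]\le5\eta$. With \eqref{eq:plus} and one more use of Observation~\ref{obs:tails}~i), we get
\[
1-9\eta\le\Pr[X_{J_{B_3}}\in R^+\cap R^-]=\E\,\Phi_{B_3}(R^+\cap R^-)\le\eta+\frac Dn\,\E|R^+\cap R^-|.
\]
So the uniform letter $u$ lies in $R^+\cap R^-$ with probability at least $1/(2D)$. Given $X$ and such a $u$, the events $u\in S_b$ and $(y,u)\in P_a$ are independent, and each has probability at least $\tau$. The lemma follows, as $S_b\subseteq S_{ab}(U)$ and $P_a\subseteq P_{ab}(U)$.
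\end{proof}

Given $a$ and $b$, we call the words $yzUs$ and $yz$ \emph{heavy} if, respectively,
\begin{equation}\label{eq:heavy}
\Pr[X_{a-1}\dots X_b=yzUs]\ge\frac\gamma{n^3}\Pr[X_{(a,b)}=U],\qquad\Pr[X_{a-1}X_a=yz]\ge\frac\gamma{n^2}.
\end{equation}
The next theorem supplies the three paths of a switch.

\begin{theorem}\label{thm:rotation}
There are positions $a,b$ with $2\le a\le b-2\le L-2$ such that the following holds. Let $U$ be distributed as $X_{(a,b)}$ and let $u,y,w,p,q,s$ be uniform in $[n]$, all independent. Then, with probability at least $\gamma$, the words $yuUs$, $wpUu$ and $yq$ are all heavy.
\end{theorem}

\begin{proof}
Choose $a\in B_1$ and $b\in B_2$ uniformly, and abbreviate $S=S_{ab}(U)$ and $P=P_{ab}(U)$. Consider the event
\begin{equation}\label{eq:event}
u,s\in S,\qquad(y,u),\ (y,q),\ (w,p)\in P.
\end{equation}
For fixed $a,b,U$, let $\alpha$ be the probability that $u\in S$ and $(y,u)\in P$. Then $S$ and $P$ have density at least $\alpha$ in $[n]$ and $[n]^2$. By the Cauchy--Schwarz inequality over $y$, the probability that $u\in S$ and $(y,u),(y,q)\in P$ is at least $\alpha^2$. So \eqref{eq:event} has conditional probability at least $\alpha^4$. By Lemma~\ref{le:overlap} and Jensen's inequality, its overall probability is at least $\kappa:=(\eta^2/(2D^3))^4=\Theta(n^{-192000\eps})$. Note that $\gamma=o(\kappa)$.

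We now discard the outcomes in which one of the three words is not heavy. Fix $a,b,U$, and let $W$ be the set of triples $(y,z,s)$ such that $(y,z)\in P$, $s\in S$, and $yzUs$ is not heavy. Let $\mu$ be the conditional law of $(X_{a-1},X_a,X_b)$ given $U$. Let $\mu'$ be the product of the conditional laws of $(X_{a-1},X_a)$ and of $X_b$. At every point of $W$ we have $\mu'\ge\eta^2/n^3$ and $\mu<\gamma/n^3\le\mu'/2$. Hence
\[
|W|/n^3\le\eta^{-2}\mu'(W)\le2\eta^{-2}d(\mu,\mu').
\]
By Pinsker's inequality, the mean of $d(\mu,\mu')$ over $U$ is at most the square root of
\[
I(X_{a-1},X_a;X_b\mid X_{(a,b)})=H(X_b|X_{(a,b)})-H(X_b|X_{(a-2,b)}).
\]
The sum of this expression over $a\in B_1$ telescopes, and is at most $2\log n$. So the probability that \eqref{eq:event} holds while $yuUs$ or $wpUu$ is not heavy is at most $4\eta^{-2}\sqrt{2\log n/M}=o(\kappa)$.

The probability that $(y,q)\in P$ while $yq$ is not heavy is at most $\eta^{-1}\Pr[X_{a-1}X_a\text{ is not heavy}]\le\gamma/\eta=o(\kappa)$. Finally, $b=a+1$ has probability $M^{-2}=o(\kappa)$. What remains has probability at least $\kappa/2\ge\gamma$, and we fix $a,b$ by averaging.
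\end{proof}

\section{Large sets of tours}\label{sec:main}

In Sections~\ref{sec:segments} and \ref{sec:placing}, $\T$ is a set of at least $n^{(1-\eps)n}$ tours. We put $r:=\lfloor2n^{1/13}\rfloor$ and $\delta:=n^{-1/4}$.

\subsection{Segments that can be combined}\label{sec:segments}

Cut the word of a tour into $\lfloor n/L\rfloor$ blocks of length $L$, followed by fewer than $L$ letters. A \emph{segment} is a pair $(j,W)$, where $j$ is the index of a block and $W\in[n]^L$. A tour \emph{contains} $(j,W)$ if its $j$-th block reads $W$. A list of segments is \emph{compatible} with a set of tours if the indices in the list are distinct and one tour of the set contains all its segments.

\begin{lemma}\label{le:stable}
There are a nonempty set $\T'\subseteq\T$ and a set $\Seg$ of segments such that:
\begin{enumerate}[i)]
\item if $\sigma_1,\dots,\sigma_i\in\Seg$ are compatible with $\T'$, where $0\le i\le r$, then so are $\sigma_1,\dots,\sigma_i,\sigma$ for all but at most $\delta|\Seg|$ segments $\sigma\in\Seg$;
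\item the word $X$ of a uniformly random segment in $\Seg$ satisfies \eqref{eq:entropy}.
\end{enumerate}
\end{lemma}

\begin{proof}
We maintain a set $\T'$ of tours and a set $I$ of block indices. Initially $\T'=\T$ and $I$ contains all indices. At all times, $\Seg$ is the set of segments that have index in $I$ and are contained in a tour of $\T'$. There are fewer than $n^{L+1}$ segments, hence at most $R:=n^{(L+1)r}$ sets of at most $r$ segments.

We work in rounds. Let $t$ be the size of $\T'$ at the start of a round. As long as some set of at most $r$ segments is contained in a positive number of tours of $\T'$ that is less than $t/(2R)$, we delete these tours. Each set is used at most once, so at least $t/2$ tours survive. If i) now holds, we stop. Otherwise we take $\sigma_1,\dots,\sigma_i$ violating i), keep only the tours that contain them, and remove their indices from $I$. This leaves at least $t/(2R)$ tours, and multiplies $|\Seg|$ by less than $1-\delta$.

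Let $k:=\lceil(L+1)\delta^{-1}\ln n\rceil+1=O(n^{1/2}\log n)$. After $k$ complete rounds, $\Seg$ would be empty. But $\T'$ and $I$ would both be nonempty, as $rk<\lfloor n/L\rfloor$, which is a contradiction. So the process stops within $k$ rounds. Since $Lrk=o(n)$, at that point
\[
|\T'|\ge|\T|\,(2R)^{-k}\ge n^{(1-\eps-o(1))n}.
\]
All tours of $\T'$ agree on the blocks outside $I$, so $|\T'|\le|\Seg|^{n/L}n^L$. It follows that $\log|\Seg|\ge(1-\eps-o(1))L\log n$. Finally $H(X)\ge\log|\Seg|-\log n$, which gives ii).
\end{proof}

We fix $\T'$, $\Seg$ and $X$ as in this lemma, and positions $a,b$ as in Theorem~\ref{thm:rotation}.

\subsection{Placing the switches}\label{sec:placing}

\begin{lemma}\label{le:place}
Every switch system with $N\le n^{1/13}$ switches has a random placement such that each admissible vector is realized by some tour of $\T$ with probability at least $1/2$.
\end{lemma}

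\begin{proof}
Let $\nu$ be the law of $\omega=(U,u,y,w)$, where $U$ is distributed as $X_{(a,b)}$, the cities $u,y,w$ are uniform, and the four components are independent. We say that $\omega$ \emph{accepts} the triple $(p,q,s)\in[n]^3$ if $wpUu$, $yq$ and $yuUs$ are heavy. Each of these words involves only one of $p,q,s$. Therefore the triples accepted by $\omega$ form a product set $\Pi(\omega)$. By Theorem~\ref{thm:rotation}, its mean density in $[n]^3$ is at least $\gamma$.

Let $\beta:=\gamma/(8N)$. Call a triple \emph{poor} if the probability that $\omega$ accepts it is less than $\beta$. The expected number of poor triples in $\Pi(\omega)$ is at most $\beta n^3$, so
\[
\E\big[\,|\Pi(\omega)|-4N\,|\{\text{poor triples in }\Pi(\omega)\}|\,\big]\ge\gamma n^3/2.
\]
Hence there is a product set $V_p\times V_q\times V_s$ of density at least $\gamma/2$ in which the fraction of poor triples is at most $1/(4N)$.

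The placement is drawn as follows. Each token independently receives a uniform city from $V_p$, $V_q$ or $V_s$, according to its type. This gives a triple for each switch $g$. If the triple is not poor, we draw $\omega_g$ from $\nu$ conditioned on accepting it. Otherwise we draw $\omega_g$ from $\nu$. These draws are independent given the triples. Let $\mathcal E$ be the event that no switch has a poor triple. Then $\Pr[\mathcal E]\ge3/4$, and on $\mathcal E$ all the paths of all switches are heavy.

Fix an admissible vector $e$, and let $C_1,\dots,C_k$ be the paths of the switches in the states given by $e$. We have $k\le2N\le r$. The \emph{range} of a path is $[a-1,a]$ if it has two letters, and $[a-1,b]$ otherwise. Call $C_1,\dots,C_i$ \emph{feasible} if there are $\sigma_1,\dots,\sigma_i\in\Seg$, compatible with $\T'$, such that each $C_l$ is the subword of $\sigma_l$ on the range of $C_l$. The empty list is feasible. If $C_1,\dots,C_k$ is feasible, then a tour of $\T$ realizes $e$, because the paths lie in different blocks.

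Let $i<k$. If $C_1,\dots,C_i$ is feasible, let $\Bad_i$ be the set of words $C$ of the same length as $C_{i+1}$ for which $C_1,\dots,C_i,C$ is not feasible. Otherwise let $\Bad_i:=\emptyset$. This set is a function of $C_1,\dots,C_i$. By Lemma~\ref{le:stable}~i), for every value of $C_1,\dots,C_i$,
\begin{equation}\label{eq:bad}
\text{the law of $X$ on the range of $C_{i+1}$ gives mass at most $\delta$ to $\Bad_i$.}
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\Pr[\mathcal E\text{ and }C_{i+1}\in\Bad_i]\le\frac2\gamma\cdot\frac1{\beta^2}\cdot\frac\delta\gamma.
\end{equation}

The path $C_{i+1}$ belongs to a switch $g$ and involves exactly one token $t$. Let $h$ be the other owner of $t$, if there is one. Consider a modified experiment in which the city of $t$ is uniform in $[n]$, and $\omega_g$ and $\omega_h$ are drawn from $\nu$ without conditioning. Everything else is drawn as before. An outcome in $\mathcal E$ is at most $(2/\gamma)\beta^{-2}$ times as likely in the original experiment as in the modified one.

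In the modified experiment, $C_{i+1}$ is independent of $C_1,\dots,C_i$. Indeed, the city of $t$ no longer influences any tuple $\omega$. It does not appear in another path, since $e$ is admissible. And the two paths of a switch in state 1 use different components of $\omega_g$, which are independent under $\nu$. Furthermore, $C_{i+1}$ equals a given word $yzUs$ with probability $\Pr[X_{(a,b)}=U]/n^3$, or a given word $yz$ with probability $1/n^2$, according to its length. By \eqref{eq:heavy} and \eqref{eq:bad}, the probability that $C_{i+1}$ is heavy and lies in $\Bad_i$ is at most $\delta/\gamma$. This proves \eqref{eq:claim}.

If $C_1,\dots,C_k$ is not feasible, then $C_{i+1}\in\Bad_i$ for some $i$. So $e$ fails to be realized with probability at most
\[
\frac14+\frac{256N^3\delta}{\gamma^4}\le\frac14+256\,n^{3/13-1/4+1/100}\le\frac12.\qedhere
\]
\end{proof}

We can now prove the structural result.

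\begin{theorem}\label{thm:structure}
Let $n$ be sufficiently large, and let $\T$ be a set of at least $n^{(1-\eps)n}$ tours. Then there are a face $F$ of $\ATSP(n)$, a coordinate projection $\rho$ and an integer $m\ge n^{1/27}$ such that
\[
\rho(C\cap F)=\COR(m)
\]
for every convex set $C$ with $\T\subseteq C\subseteq\ATSP(n)$.
\end{theorem}

\begin{proof}
Take the switch system of Lemma~\ref{le:system} with parameter $m_0:=\lfloor n^{1/26}/4\rfloor$, so that $N\le n^{1/13}$. By Lemma~\ref{le:place} and averaging, there is a placement in which $e(b)$ is realized by a tour of $\T$ for at least half of the vectors $b\in\{0,1\}^{m_0}$. By Lemma~\ref{le:sauer}, these vectors project onto $\{0,1\}^I$ for a set $I$ of size $m:=\lfloor m_0/2\rfloor\ge n^{1/27}$.

Let $F_0$ and $\rho_0$ be as in Lemma~\ref{le:face}. Since $\rho_0(F_0)\subseteq A$ and $G$ is a face of $A$, the set $F:=F_0\cap\rho_0^{-1}(G)$ is a face of $\ATSP(n)$. Let $\rho$ consist of the coordinates of $\rho_0$ that give the products $b_ib_j$ for $i\le j$ in $I$. Then $\rho(F)\subseteq\COR(m)$, and every vertex of $\COR(m)$ is the image of a tour in $\T\cap F$.
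\end{proof}

\subsection{The number of binary variables}

\begin{theorem}\label{thm:union}
Let $n$ be sufficiently large, and let $P$ be $\ATSP(n)$ or $\STSP(n)$. Assume that $P=\conv(C_1\cup\dots\cup C_K)$, where each $C_i$ is an affine image of a polyhedron of size at most $2^{n^{1/30}}$ or of a spectrahedron of size at most $2^{n^{1/200}}$. Then
\[
\log K\ge10^{-10}\,n\log n.
\]
\end{theorem}

\begin{proof}
We first reduce to the asymmetric case. If $P=\ATSP(n)$, let $n':=n$. If $P=\STSP(n)$, let $n':=\lfloor n/3\rfloor$ and use the following standard construction. Replace each city $v\in[n']$ with a path from $v^-$ to $v^+$ on at least three vertices, using $n$ vertices in total, and add the edge $v^+w^-$ for each arc $vw$. The Hamiltonian cycles of this graph correspond to the tours on $[n']$. So $\ATSP(n')$ is affinely isomorphic to a face of $P$. Intersecting the sets $C_i$ with the affine hull of this face does not increase sizes. We may therefore assume that $\ATSP(n')=\conv(C_1\cup\dots\cup C_K)$.

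Each tour is a vertex of $\ATSP(n')$, and hence belongs to some $C_i$. Suppose that one set $C_i$ contains $n'^{(1-\eps)n'}$ tours. By Theorem~\ref{thm:structure}, adding equations to its description gives a polyhedron or spectrahedron that has $\COR(m)$ as an affine image, with $m\ge n'^{1/27}$. This contradicts Theorem~\ref{thm:cor}, since $1/27>1/30$ and $2/(13\cdot27)>1/200$. Thus
\[
K\ge(n'-1)!\,/\,n'^{(1-\eps)n'}\ge n'^{\,\eps n'/2},
\]
and $\frac\eps2n'\log n'\ge10^{-10}n\log n$.
\end{proof}

Observation~\ref{obs:union} and Lemma~\ref{le:upper} now give the answer to our question.

\begin{corollary}\label{cor:binary}
Let $P$ be $\ATSP(n)$ or $\STSP(n)$. Consider linear formulations of $P$ of size at most $2^{n^{1/30}}$, and semidefinite formulations of size at most $2^{n^{1/200}}$.
\begin{enumerate}[i)]
\item The minimum number of binary variables in such a binary formulation is $\Theta(n\log n)$. This order is attained by a linear formulation of size $O(n^3)$.
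\item In every such binary formulation, $\Omega(n\log n)$ variables must be convexified before the projection equals $P$.
\item If such a formulation has general integer variables that take $k_1,k_2,\dots$ values, then $\sum_i\log k_i=\Omega(n\log n)$.
\end{enumerate}
\end{corollary}

\subsection{Unions of two matchings}

Let $n$ be even, and split $[n]$ into a left and a right half. In the problem of Raz and Spieker \cite{RS}, Alice holds a perfect matching directed from left to right, Bob holds one directed from right to left, and they must decide whether the union is a tour. The nondeterministic communication complexity is the logarithm of the least number of rectangles $\mathcal A\times\mathcal B$ that consist of yes-instances and cover all of them. It is $O(n\log n)$, as a whole tour can serve as a certificate.

\begin{corollary}\label{cor:RS}
The nondeterministic communication complexity of this problem is $\Theta(n\log n)$.
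\end{corollary}

\begin{proof}
There are $(n/2)!\,(n/2-1)!=n^{(1-o(1))n}$ yes-instances. So it suffices to show that no rectangle of yes-instances has $n^{(1-\eps)n}$ elements. Suppose that one does, and view it as a set $\T$ of tours. By Lemma~\ref{le:stable}~ii) and Theorem~\ref{thm:rotation}, there are a nonempty path $U$ with $|U|<L$ and a city $u$ such that one tour of $\T$ contains $uU$ and another contains $Uu$.

Consider the cycle formed by $U$ and $u$. The first tour contains all its arcs except the one entering $u$, and the second contains all its arcs except the one leaving $u$. These two arcs belong to different players. Hence one of the two tours contains all of Alice's arcs on the cycle, and the other contains all of Bob's. Take Alice's matching from the former and Bob's matching from the latter. This pair lies in the rectangle, but its union contains a subtour, a contradiction.
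\end{proof}

\section{Conclusion}

The logarithmic encoding of the sequence of the cities is optimal for the TSP up to a constant factor. This holds among all compact linear and semidefinite models and all binarizations of their variables (Corollary~\ref{cor:binary}). The reason is that the hardness of the polytope is present in every set of $n^{(1-\eps)n}$ tours (Theorem~\ref{thm:structure}). This gives a superlinear bound on the number of binary variables for a polytope whose extension complexity is only $2^{O(n)}$.

We have not settled the case of general integer variables. Corollary~\ref{cor:binary}~iii) bounds the total number of bits, so it forces $\Omega(n\log n)$ variables when their ranges are bounded by a constant, and $\Omega(n)$ variables when their ranges are polynomial. Whether $o(n\log n)$ general integer variables can suffice is our first open question. A positive answer would show that every binarization of such a model has to increase the number of integer variables by an unbounded factor.

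The second question concerns the constants. Lemma~\ref{le:upper} uses $(\frac12+o(1))\,n\log n$ binary variables, and we do not know whether the factor $\frac12$ can be improved. It would also be interesting to determine how the number of binary variables decreases from $\Theta(n\log n)$ to zero as the size grows from $2^{n^{1/30}}$ to $2^{\Theta(n)}$.

\end{document}
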